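\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\QZ}{\wedge\IQ/\ZZ}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\TAF}{\mathrm{TAF}}
\newcommand{\tmf}{\mathrm{tmf}}
\newcommand{\MT}{\mathrm{MT}}
\newcommand{\MF}{\mathrm{MF}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Frob}{\mathrm{Frob}}
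\renewcommand{\paragraph}[1]{\medskip\noindent\textbf{#1}. }

\begin{document}

\title{A Witten Genus for Topological Automorphic Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct $E_\infty$ orientations of the spectra of topological automorphic forms on $U(1,n-1)$, for every height $n\geq 3$. The source is a bordism spectrum of string manifolds whose tangent bundle is lifted to a class in $\tmf$-cohomology. The characteristic series consists of Eisenstein series and other theta lifts, normalized by a CM period. The resulting genus is given by a product of Borcherds type that extends Witten's formula.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Motivating goals}

\subsubsection{Homotopy theory}
This paper extends the Witten genus, as a map of $E_\infty$ ring spectra, to cohomology theories of arbitrary chromatic height.

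Ando, Hopkins, and Rezk refined the Witten genus to an $E_\infty$ map $M\mathrm{String}\to\tmf$ \cite{AHR}. Its characteristic series is made of the level one Eisenstein series, and its construction rests on their Kummer congruences. Behrens and Lawson attached spectra $\TAF$ of height $n$ to unitary Shimura varieties of signature $(1,n-1)$ \cite{BL}. Behrens, Hopkins, and Naumann then proposed to find a Witten genus for $\TAF$, using Eisenstein series on unitary groups \cite{Beh}. Their proposal is one of the two motivations for Eischen's $p$-adic Eisenstein measure \cite[Section 1.1.2]{Eis}.

The choice of bordism theory is part of this problem. Hui and Luecke have shown that at the prime $2$, the spectra $MO\langle j\rangle$, $j\geq 8$, are all $K(3)$-acyclic \cite[Theorem A]{HL}. So at that prime none of them orients $\TAF$ when $n\geq3$.

\subsubsection{Number theory}
The arithmetic suggests which bordism theory to use. Eisenstein series on $U(1,n-1)$ arise as theta lifts of elliptic Eisenstein series. The formula for the lift involves all the Fourier coefficients of the elliptic series, and those whose index is divisible by $p$ do not vary $p$-adically continuously with the weight.

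We therefore interpolate the lift itself, as an operator on all modular forms of level one. In the resulting Kummer congruences, the polynomial test functions on $\ZZ_p^\times$ are replaced by Katz's divided congruences \cite{Ka75}. Topologically, this replaces $ko$ by $\tmf$.

\subsection{Main results}
Fix an imaginary quadratic field, a prime $p$ that splits in it, an integer $n\geq3$, and a neat level prime to $p$. We take $\TAF$ over $W(\bar{\mathbb F}_p)$. Let $m\geq n/4$ be an integer, and put $Y=\Sigma^{8m}\tmf$. A class $\xi\in Y^0(X)$ has a $q$-expansion $\sum_j\xi_jq^j$, whose coefficients are virtual real vector bundles of rank zero on $X$. Let $\MT_a$ be the bordism spectrum of manifolds $X$ equipped with a class $\xi$ and an identification of $a\xi_0$ with the stable tangent bundle. It is an $E_\infty$ ring, and it maps to $M\mathrm{String}$.

Our main result, Theorem \ref{main}, is the construction of an $E_\infty$ map
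\[
\MT_N\longrightarrow\TAF
\]
whose characteristic series sends a level one modular form $f$ to $N\Phi_f$. Here $\Phi_f$ is the Gritsenko lift of $f$, restricted to $U(1,n-1)$ and normalized by a CM period. In particular, Eisenstein series go to pullbacks of Eisenstein series.

The integer $N$ is an explicit power of $p$. It equals $1$ if $n<2p-2$ and the level is small enough. For any fixed Shimura variety, it equals $1$ for all but finitely many split $p$. In the first of these cases, the genus of $(X,\xi)$ is, up to the period,
\begin{equation}\label{introgenus}
\int_X\hat A(X)\,\ch\bigotimes_{\lambda}\Sym_{q^\lambda}\bigl(\xi_{Q(\lambda)}\otimes\IC\bigr),
\end{equation}
where $\lambda$ runs over the nonzero vectors in the closed positive cone of a Lorentzian lattice with quadratic form $Q$ (Corollary \ref{genus}). The factors on a single isotropic ray make up Witten's product. We also deduce that $N$ times the theta lift of cusp forms is induced by a map of spectra into the units of $\TAF$ (Corollary \ref{cusp}).

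The proof has two parts. Section \ref{lifts} proves Kummer congruences for the values of $\Phi_f$ at a set of CM points that is dense modulo $p$. Section \ref{units} proves an integrality theorem for the units of $\TAF$. It shows that, up to the factor $N$, these congruences at height one remove the obstructions at all heights $2,\ldots,n$ as well.

\subsection{Relationship with prior results}
We use the framework of \cite{AHR}, which treats heights one and two. Wilson extended that work to modular curves with level structure \cite{Wil}. In height three, von Bodecker and Thyssen constructed a genus with values in Picard modular forms and obtained Landweber exact homology theories from it at $p=7,13$ \cite{vBT}. Thom spectra over infinite loop spaces other than covers of $BO$ and $BU$ have been used before. For example, one over $\Omega^\infty\Sigma^2MU$ orients even $E_\infty$ rings for reasons of parity \cite{HRW}. That argument does not apply here, since $\tmf$ does not have even cells. To our knowledge, no $E_\infty$ orientation of $\TAF$ with an explicit automorphic characteristic series was previously known for any $n\geq3$.

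The lift is due to Gritsenko and Borcherds \cite{Gri,Bor}. Its restriction to a unitary group is a form of Kudla's lift \cite{Kud}, whose variation in Hida families on $U(2,1)$ is studied in \cite{Iud}. Our treatment of periods and CM values follows \cite{Ka76,Eis}, and our density argument uses Chai's method of local stabilizers \cite{Cha}. The integrality theorem is in the spirit of the Hattori--Stong theorem.

We note three limits on the scope of the result.
\begin{enumerate}
\item Formula \eqref{introgenus} involves all the $\xi_j$. We do not construct an orientation whose source is $M\mathrm{String}$ itself.
\item We work over $W(\bar{\mathbb F}_p)$, where the $p$-adic period is defined, and do not claim descent to $\ZZ_p$.
\item When $N>1$, we do not claim that our value of $N$ is optimal.
\end{enumerate}

\section{Theta lifts on certain unitary groups}\label{lifts}

\subsection{Unitary groups}
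Let $K\subset\IC$ be an imaginary quadratic field of discriminant $D$, with ring of integers $\OO$, and let $p$ split in $K$. Put $W=W(\bar{\mathbb F}_p)$, with Frobenius $\sigma$, and fix an embedding $W\subset\IC$. Then $\OO\subset\ZZ_p$, and we put $u=\OO\cap pW$.

Let $V$ be a $K$-vector space with a hermitian form $\langle\,,\rangle$ of signature $(1,n-1)$, $n\geq 3$, linear in the first variable. Let $L\subset V$ be a self-dual $\OO_{(p)}$-lattice. We also view $V$ as a rational quadratic space of signature $(2,2n-2)$, with
\[
Q(v)=\langle v,v\rangle,\qquad (v,v')=\tr_{K/\IQ}\langle v,v'\rangle .
\]
The lattice $L$ is self-dual for $(\,,)$ too.

\paragraph{The Shimura variety}
Fix a neat compact open subgroup of $GU(V)(\mathbb A^{p,\infty})$. Let $\Sh$ be the corresponding moduli scheme over $W$ of $n$-dimensional abelian schemes $A$ with $\OO$-action, polarization, and level structure, up to prime-to-$p$ isogeny \cite{BL,Lan}. We normalize the signature so that $\GG=A[u^\infty]$ has dimension one; its height is $n$. The scheme $\Sh$ is smooth and quasi-projective of relative dimension $n-1$. By Serre--Tate theory, $\GG$ is the universal deformation of its fiber at each closed point of the special fiber $S$. Let $\omega$ be the rank one summand of the invariant differentials of $A$ on which $\OO$ acts through $\OO\subset W$.

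\paragraph{Automorphic forms}
Let $\BB$ be the ball of positive lines in $V\otimes\IR$. Then $\Sh(\IC)$ is a finite disjoint union of quotients $\Gamma_i\backslash\BB$, where the $\Gamma_i\subset U(L)$ are congruence subgroups of level prime to $p$. The abelian variety attached to a line $\IC z$ has $H_1(A,\ZZ_{(p)})=L$, with complex structure $i$ on $\IC z$ and $-i$ on $z^\perp$. Integration identifies the nonzero elements of $\omega$ over $\BB$ with the cone
\[
\CC(V)=\{\langle\,\cdot\,,z\rangle : z\in V\otimes\IR,\ Q(z)>0\}\subset\Hom_K(V,\IC).
\]
A section of $\omega^k$ on $\Gamma_i\backslash\BB$ is thus a $\Gamma_i$-invariant holomorphic function on $\CC(V)$ that is homogeneous of degree $-k$. Since $n\geq3$, every such section is algebraic, by Koecher's principle.

\paragraph{A CM period}
Let $E_0/W$ be an elliptic curve with complex multiplication by $\OO$, acting on the Lie algebra through $\OO\subset W$. It is the canonical lift of its ordinary reduction. Fix an isomorphism $\hat E_0\cong\hat\GG_m$, and let $\omega_0$ be the pullback of $dT/T$. Choose $\Omega\in\IC^\times$ such that the periods of $\omega_0$ on $H_1(E_0(\IC),\ZZ_{(p)})$ form the lattice $\OO_{(p)}\Omega$. Thus $\Omega$ is a ratio of the usual complex and $p$-adic periods.

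\subsection{Certain theta lifts}\label{theta}
An \emph{auxiliary lattice} is an even unimodular $\ZZ$-lattice $M$ of signature $(2,8m+2)$, together with an isometric embedding $V\subset M\otimes\IQ$ such that $V\cap M_{(p)}=L$. Since $8m+4\geq2n\geq 6$, we have
\begin{equation}\label{conn}
8m\geq n+2.
\end{equation}
We let $U(V)$ act trivially on $V^\perp$, and we call $M$ \emph{invariant} if every $\Gamma_i$ preserves it.

\begin{lem}\label{lattice}
Auxiliary lattices exist for every $m\geq n/4$. The $\Gamma_i$-orbits of an auxiliary lattice are finite, and the lattice becomes invariant at a sufficiently small level.
\end{lem}
\begin{proof}
Choose a maximal even $\ZZ$-lattice $\Lambda\subset V$ with $\Lambda_{(p)}=L$. Its discriminant form is anisotropic, so $\Lambda^\vee/\Lambda$ is generated by at most three elements. As $8m+4-2n>3$, Nikulin's theorem \cite[Corollary 1.12.3]{Nik} embeds $\Lambda$ primitively in an even unimodular lattice of signature $(2,8m+2)$.

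For any auxiliary $M$, put $\Lambda=M\cap V$. An isometry of $\Lambda$ that acts trivially on $\Lambda^\vee/\Lambda$ preserves $M$. These conditions define a congruence subgroup of $U(L)$ of level prime to $p$, which gives the other assertions.
\end{proof}

Fix an auxiliary lattice $M$. Extending functionals by zero on $V^\perp$ embeds $\CC(V)$ in one connected component $\CC(M)$ of
\[
\{w\in\Hom(M,\IC): (w,w)=0,\ (w,\bar w)>0\}.
\]
Let $e\in M$ be primitive and isotropic. On the tube domain $\{w\in\CC(M):w(e)=2\pi i\}$, put $q^\lambda=\exp w(\lambda)$ for $\lambda\in(M\cap e^\perp)/\ZZ e$. The set
\[
P_e=\{\lambda\in(M\cap e^\perp)/\ZZ e : Q(\lambda)\geq0,\ |q^\lambda|<1\}
\]
does not depend on $w$.

Let $\MF_j$ denote the space of modular forms of level one and weight $j$ with rational Fourier coefficients. We use the following case of \cite[Theorem 14.3]{Bor}. For $k\geq 4m$ even and $f=\sum c_f(j)q^j\in\MF_{k-4m}$, there is a holomorphic function $G_f=G_f^M$ on $\CC(M)$, homogeneous of degree $-k$ and invariant under the isometries of $M$ that preserve $\CC(M)$, whose expansion at every $e$ is
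\begin{equation}\label{expansion}
G_f=-\frac{B_k}{2k}c_f(0)+\sum_{\lambda\in P_e}\sum_{d\geq1}d^{k-1}c_f(Q(\lambda))\,q^{d\lambda}.
\end{equation}
Here $B_k$ is the Bernoulli number. If $f$ is an Eisenstein series and $k>8m+2$, then $G_f$ is the Eisenstein series of the zero-dimensional cusp (see \cite{Kie}); our proofs do not need this fact.

Define an automorphic form $\Phi_f$ of weight $k$ on $\Sh(\IC)$ by
\begin{equation}\label{Phi}
\Phi_f=\Bigl(\frac{2\pi i}{\Omega}\Bigr)^k\frac1{|\Gamma_iM|}\sum_{M'\in\Gamma_iM}G_f^{M'}\Big|_{\CC(V)}\qquad\text{on }\Gamma_i\backslash\BB .
\end{equation}
Let $\epsilon$ be the largest power of $p$ that divides one of the numbers $|\Gamma_iM|$. If $M$ is invariant, the sum has one term and $\epsilon=1$.

\subsection{A dense set of CM points}
Let $z\in L$ be a vector such that $Q(z)$ is positive and a $p$-adic unit. Then $L=\OO_{(p)}z\oplus(L\cap z^\perp)$. The abelian variety at $\IC z$ is therefore $\OO$-linearly prime-to-$p$ isogenous to $E_0\times\bar E_0^{n-1}$, where $\bar E_0$ denotes $E_0$ with the conjugate action. All endomorphisms and all prime-to-$p$ torsion points of $E_0$ are defined over $W$. Hence the image of $\IC z$ in $\Gamma_i\backslash\BB$ is a point $x\in\Sh(W)$, and
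\begin{equation}\label{split}
\GG_x\cong\mu_{p^\infty}\times(\IQ_p/\ZZ_p)^{n-1}.
\end{equation}
We choose this isomorphism so that $dT/T$ corresponds to the differential
\[
w_z=\Omega\langle\,\cdot\,,z\rangle .
\]
This is possible because $w_z(L)=\OO_{(p)}\Omega$.

We call these the \emph{split CM points}. They are exactly the points of $\Sh(W)$ in the $\OO$-linear prime-to-$p$ isogeny class of $E_0\times\bar E_0^{n-1}$, since such an isogeny splits $L$ orthogonally. We fix one $z$ for each split CM point $x$. For a form $\Phi$ of weight $k$, we write $\Phi(x)$ for $\Phi(w_z)$.

\begin{lem}\label{dense}
The split CM points are dense in $\Sh(\IC)$, and their reductions are Zariski dense in $S$.
\end{lem}
\begin{proof}
The first assertion is weak approximation in $V$ at $p$ and $\infty$. By \eqref{split} and Serre--Tate theory, distinct split CM points have distinct reductions. The connected components of $S$ correspond to those of $\Sh(\IC)$ \cite[Corollary 6.4.1.2]{Lan}. So each component $S^\circ$ of $S$ contains infinitely many reductions.

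Let $Z$ be the reduced closure of the set of reductions. We can choose a split CM point $x$ whose reduction $\bar x\in S^\circ$ is a smooth point of $Z$ at which $Z$ has positive dimension. The set of split CM points is stable under prime-to-$p$ Hecke correspondences. These are finite \'etale, so $Z$ is stable too. It follows that the completion of $Z$ at $\bar x$ is stable under the group $U(L\cap z^\perp)$ of self-quasi-isogenies, acting on the deformation space of $\GG_{\bar x}$.

By weak approximation, this group has dense image in the automorphism group $GL_{n-1}(\ZZ_p)$ of the \'etale part of $\GG_{\bar x}$. The deformation space is $\Hom(\ZZ_p^{n-1},\hat\GG_m)$, and its tangent space is an absolutely irreducible representation of $GL_{n-1}(\mathbb F_p)$. Hence $T_{\bar x}Z=T_{\bar x}S$, and $Z$ contains $S^\circ$.
\end{proof}

\subsection{Kummer congruences}
By a \emph{divided congruence} we mean a finite family $f_k\in\MF_{k-4m}$ such that
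\[
\sum_kd^kf_k(q)\in\ZZ_{(p)}[[q]]\qquad\text{for all positive integers $d$ prime to $p$}.
\]

\begin{prop}\label{kummer}
Each $\Phi_f$ lies in $H^0(\Sh,\omega^k)\otimes\IQ$. For every split CM point $x$ and every divided congruence $(f_k)$,
\begin{equation}\label{kummereq}
\epsilon\sum_k\bigl(1-p^{k-1}\sigma\bigr)\Bigl(\Phi_{f_k}(x)+\frac{B_k}{2k}c_{f_k}(0)\Bigr)\in W.
\end{equation}
\end{prop}
\begin{proof}
For an auxiliary lattice $M$, put $g(f)=G^M_f(\Omega w_z/2\pi i)$. We will show that $g(f)\in W[1/p]$, and that \eqref{kummereq} holds with $g(f_k)$ in place of $\Phi_{f_k}(x)$ and without the factor $\epsilon$. Averaging over $\Gamma_iM$ then gives \eqref{kummereq}. It also shows that $\Phi_f$ has values in $W[1/p]$ at a Zariski dense set of $W[1/p]$-points, so that $\Phi_f$ is defined over $W[1/p]$. The method is to pass a product of two modular curves through $x$.

\emph{Step 1: a hyperbolic plane containing $z$.}
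We may identify $L\otimes\ZZ_p$ with $\ZZ_p^n\times\ZZ_p^n$ so that $Q(a,b)=a\cdot b$ and $z=(\delta_1,Q(z)\delta_1)$, where $(\delta_j)$ is the standard basis. The vector $(\delta_1+\delta_2,\delta_1-\delta_2)$ is isotropic, and its hermitian pairing with $z$ is a unit. The form $Q$ is indefinite in at least six variables, so it is isotropic over $\IQ$, and its quadric satisfies weak approximation. Hence there is an isotropic $e\in L$ with $\langle e,z\rangle\in\OO_{(p)}^\times$. After scaling by $\ZZ_{(p)}^\times$, it is primitive in $M$.

The lattice $L_1=\OO_{(p)}e+\OO_{(p)}z$ is self-dual. Since the trace $\OO_{(p)}\to\ZZ_{(p)}$ is onto, $L_1$ has a basis $e,e'$ with $Q(e')=0$ and $\langle e,e'\rangle=1/\sqrt D$. Put $H=\ZZ e+\ZZ e'$ and $V_1=L_1\otimes\IQ$. Then $L_1=\OO_{(p)}\otimes H$, and $(\,,)$ is the tensor product of two alternating forms. Moreover, $L_1$ is an orthogonal summand of $M_{(p)}$, and the complement $V_1^\perp\subset M\otimes\IQ$ is negative definite.

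Write $z=ae+be'$. Then $Q(z)=(a\bar b-\bar ab)/\sqrt D$ is, up to sign, the determinant of $a,b$ in a basis of $\OO$. It is a unit, so $a,b$ is a $\ZZ_{(p)}$-basis of $\OO_{(p)}$. Since $w_z(e)=\Omega\bar b/\sqrt D$ and $w_z(e')=-\Omega\bar a/\sqrt D$, we get
\begin{equation}\label{periods}
w_z(H)\otimes\ZZ_{(p)}=\OO_{(p)}\Omega .
\end{equation}
Changing the sign of $e'$ if necessary, assume that $\tau_1=w_z(e')/w_z(e)$ is in the upper half plane $\mathfrak H$. Write $\OO=\ZZ+\ZZ\tau_2$ with $\tau_2\in\mathfrak H$.

\emph{Step 2: restriction to $\mathfrak H\times\mathfrak H$.}
For $t=(t_1,t_2)\in\mathfrak H^2$, let $w_t$ be the functional that vanishes on $V_1^\perp$ and takes the values
\[
2\pi i,\quad 2\pi i\,t_1,\quad 2\pi i\,t_2,\quad 2\pi i\,t_1t_2\qquad\text{on}\qquad e,\quad e',\quad\tau_2e,\quad\tau_2e'.
\]
It is isotropic, and $(w_t,\bar w_t)$ never vanishes. At $\tau=(\tau_1,\tau_2)$ it equals $2\pi i\,w_z/w_z(e)$. So $w_t\in\CC(M)$ for all $t$, and we can put $F_f(t)=G_f(w_t)$.

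The group $SL(H)\times SL(\OO)$ acts on $V_1=K\otimes H$ by isometries preserving $L_1$. It therefore preserves $M_{(p)}$, and a subgroup $\Gamma(\nu)\times\Gamma(\nu)$ preserves $M$, for some $\nu\geq3$ prime to $p$. Thus $F_f$ transforms with weight $(k,k)$ under this subgroup.

The projection to $V_1$ of a vector $\lambda\in M\cap e^\perp$ has the form $s_0e+s_1e'+s_2\tau_2e$. After enlarging $\nu$, still prime to $p$, we have $s_j\in\nu^{-1}\ZZ$. Then
\begin{equation}\label{monomial}
q^\lambda=\zeta q_1^{s_1}q_2^{s_2},\qquad \zeta=\exp(2\pi is_0)\in\mu_\nu,\quad q_j=\exp(2\pi it_j).
\end{equation}
If $\lambda\in P_e$, then $s_1,s_2$ are nonnegative and not both zero. Each pair $(s_1,s_2)$ comes from finitely many $\lambda\in P_e$, because $Q(\lambda)\geq0$ and $V_1^\perp$ is negative definite. The same computation at the translates of $e$ shows that $F_f$ is holomorphic at the other cusps. Hence $F_f$ is a finite sum of products of two modular forms of weight $k$ and level $\nu$, with coefficients in $\IQ(\mu_\nu)\subset W[1/p]$.

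\emph{Step 3: the value at $x$.}
By homogeneity,
\[
g(f)=\Bigl(\frac{2\pi i}{w_z(e)}\Bigr)^k\Bigl(\frac{2\pi i}{\Omega}\Bigr)^kF_f(\tau_1,\tau_2).
\]
This is the algebraic value of $F_f$ at the two elliptic curves with differentials whose period lattices are $w_z(H)$ and $\OO\Omega$, with the level structures given by our bases. By \eqref{periods}, each of the two is obtained from $(E_0,\omega_0)$ by a prime-to-$p$ quasi-isogeny. So both curves, with their level structures, are canonical lifts over $W$, and both differentials come from isomorphisms of the formal groups with $\hat\GG_m$. In particular $g(f)\in W[1/p]$.

\emph{Step 4: the congruence.}
Let $\mathcal V$ be the completed tensor square, over $W$, of Katz's ring of $p$-adic modular functions of level $\Gamma(\nu)$, with the Weil pairing fixed (see \cite[Chapter V]{Ka76}). Its elements are functions of two elliptic curves with level structures and trivialized formal groups. Each $F_f$ lies in $\mathcal V[1/p]$. The $q$-expansion map is injective modulo $p$ on each factor, and hence on $\mathcal V$. So an element of $\mathcal V[1/p]$ with integral $q$-expansion lies in $\mathcal V$.

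Division by the two canonical subgroups gives a $\sigma$-semilinear endomorphism $\Frob$ of $\mathcal V$. On expansions it sends $q_j^{1/\nu}$ to $q_j^{p/\nu}$, so it sends the monomial \eqref{monomial} to $q^{p\lambda}$. By \eqref{expansion}, the element
\[
\sum_k\bigl(1-p^{k-1}\Frob\bigr)\Bigl(F_{f_k}+\frac{B_k}{2k}c_{f_k}(0)\Bigr)
\]
has expansion
\[
\sum_{\lambda\in P_e}\ \sum_{p\nmid d}d^{-1}\Bigl(\sum_kd^kc_{f_k}(Q(\lambda))\Bigr)q^{d\lambda}.
\]
This is integral, so the element lies in $\mathcal V$. Finally, the quotient of a canonical lift by its canonical subgroup is its $\sigma$-conjugate, compatibly with level structure and trivialization. Evaluation at the point of Step 3 therefore carries $\Frob$ to $\sigma$, and the congruence follows.
\end{proof}

\section{Adams operations and the units of $\TAF$}\label{units}
In this section and the next, all spectra are localized at $p$. We write $Z\QZ$ for the cofiber of the rationalization $Z\to Z_\IQ$, and $F(-,-)$ for function spectra. Fix a prime $r\neq p$ that is a primitive root modulo $p$.

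\subsection{Topological automorphic forms}
Lurie's theorem (\cite[Theorem 8.1.4]{BL}, proved in \cite{Da1}) attaches to $\GG$ a sheaf $U\mapsto R_U$ of $E_\infty$ rings on the $p$-adic completion $\widehat\Sh$. We index it by the open subsets $U$ of $S$, and put
\[
R=R_S=\TAF .
\]
Suppose $U$ is affine, and let $\mathrm{Spf}\,B$ be the corresponding open subset of $\widehat\Sh$. Then $R_U$ is even and Landweber exact, $\pi_{2j}R_U=\omega^j(\mathrm{Spf}\,B)$, and the formal group of $R_U$ is that of $\GG$. In particular $R_U$ is $E(n)$-local. So is $R$, which is a finite limit of such rings.

The sheaf is functorial for automorphisms of $\GG$. The scalars $r^{\pm1}$ thus give an automorphism $\psi$ of the sheaf that acts on $\pi_{2j}R_U$ by $r^j$ for affine $U$.

Let $KU_W$ be the Lubin--Tate spectrum of $\hat\GG_m$ over $\bar{\mathbb F}_p$. It is an $E_\infty$ $KU$-algebra with homotopy ring $W[\beta^{\pm1}]$.

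\begin{lem}\label{evaluation}
Let $x$ be a split CM point whose reduction lies in the affine open set $U$. There is an $E_\infty$ map $\ev_x:R_U\to KU_W$ that sends $\Phi\in\pi_{2k}R_U$ to $\Phi(x)\beta^k$.
\end{lem}
\begin{proof}
By construction, $R_U$ is the orientation classifier of the universal spectral deformation of $\GG|_{\mathrm{Spf}\,B}$. That deformation is formally \'etale over the spectral moduli stack of $p$-divisible groups \cite{Da1}. The group on the right of \eqref{split} is defined over the spherical Witt vectors $\mathbb S_W$. Hence $x$ lifts to an $\mathbb S_W$-point of the deformation at which the universal group is this one. Over $KU_W$, this group has its standard orientation, for which $dT/T$ corresponds to $\beta$ \cite[Section 6.5]{Lur}. The orientation gives $\ev_x$.
\end{proof}

We also write $\ev_x$ for the composite $R\to R_U\to KU_W$.

\subsection{Thom spectra and characteristic maps}\label{thom}
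Let $Y=\Sigma^{8m}\tmf$, so that $\pi_{2k}Y\otimes\IQ=\MF_{k-4m}$. The $q$-expansion map and Bott periodicity give a map $Y\to KO[[q]]$. Its constant term lifts to
\[
\kappa:Y\to\Sigma^{8m}ko=\tau_{\geq8m}ko .
\]
Let $\MT_a$ be the $E_\infty$ Thom spectrum of the infinite loop map $\Omega^\infty(a\kappa):\Omega^\infty Y\to BO$.

For an $E_\infty$ ring $A$, let $sl_1A$ be the connected cover of its spectrum of units $gl_1A$. The usual logarithm identifies $(sl_1A)_\IQ$ with the connected cover of $A_\IQ$. Given an $E_\infty$ map $\MT_a\to A$, the Thom class of rational cohomology is $\exp(b)$ times the Thom class of this orientation, for a map
\[
b:Y\to(sl_1A)_\IQ .
\]
We call $b$ the \emph{characteristic map}. It amounts to a family of linear maps $\MF_{k-4m}\to\pi_{2k}A\otimes\IQ$.

For example, the Atiyah--Bott--Shapiro orientation is an $E_\infty$ map \cite{AHR}. As $\log\hat A(\xi_0)=-\sum_k\frac{B_k}{2k}\ch_k(\xi_0\otimes\IC)$, the composite $\MT_1\to M\mathrm{Spin}\to KO\to KU_W$ has characteristic map
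\begin{equation}\label{abs}
b^{\hat A}(f)=-\frac{B_k}{2k}c_f(0)\beta^k .
\end{equation}

The spectrum $sl_1\mathbb S$ is rationally trivial, so $\Sigma sl_1\mathbb S\simeq sl_1\mathbb S\QZ$. Composing $\kappa$ with the $J$-homomorphism and the unit of $A$ therefore gives the \emph{stable Miller invariant}
\[
\mu_A:Y\to sl_1A\QZ ,
\]
which is natural in $A$. By \cite{ABGHR}, an $E_\infty$ map $\MT_a\to A$ is a nullhomotopy of the composite of $a\mu_A$ with the boundary map $sl_1A\QZ\to\Sigma sl_1A$. Such a nullhomotopy is a lift of $a\mu_A$ to $(sl_1A)_\IQ$, and the lift records the ratio of the two Thom classes. With the appropriate sign for $\mu_A$, we thus have the following criterion, as in \cite[Sections 3 and 5]{AHR}.

\begin{lem}\label{criterion}
A map $b:Y\to(sl_1A)_\IQ$ is the characteristic map of an $E_\infty$ map $\MT_a\to A$ if and only if its image $\bar b\in[Y,sl_1A\QZ]$ equals $a\mu_A$. \qed
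\end{lem}

\paragraph{Adams operations}
Davies constructs a self-equivalence $\psi^r$ of $\tmf$ that is compatible under $q$-expansion with the Adams operations on $KO[[q]]$ and $KO$ \cite[Theorems A and B]{Da2}. Put $\psi_Y=r^{4m}\Sigma^{8m}\psi^r$. Then $\psi_Y$ acts on $\pi_{2k}Y\otimes\IQ$ by $r^k$, and $\kappa\psi_Y\simeq\psi^r\kappa$. For any spectrum $Z$ built functorially from the sheaf $U\mapsto R_U$, define an operator on $F(Y,Z)$ by
\[
\Psi(\alpha)=\psi\circ\alpha\circ\psi_Y^{-1}.
\]

\begin{lem}\label{adams}
We have $\Psi(2\mu_R)=2\mu_R$.
\end{lem}
\begin{proof}
Naturality gives $\psi\mu_R=\mu_R$. The complex stable Adams conjecture, proved in \cite[Corollary 9.5]{Fri} (see also \cite{BK}), states that the $p$-local map of spectra $J_\IC:bu\to\Sigma sl_1\mathbb S$ satisfies $J_\IC\psi^r\simeq J_\IC$. Twice the real $J$-homomorphism is the composite of complexification with $J_\IC$, and complexification commutes with $\psi^r$. Hence $2\mu_R\psi_Y=2\mu_R$.
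\end{proof}

\subsection{An integrality theorem}
Let $L_h$ denote $E(h)$-localization. For $h\geq1$, let $C_hZ$ be the cofiber of $L_hZ\to L_{h-1}Z$. We use three facts about the units of an $E_\infty$ ring $A$.

\begin{enumerate}
\item[(U1)] There is an equivalence $C_h\,sl_1A\simeq C_hA$, natural in $A$. Indeed, $C_h\simeq C_hL_{K(h)}$ \cite[Theorem 6.19]{HS}, and $L_{K(h)}$ factors through the base component of $\Omega^\infty$, by the theorem of Bousfield and Kuhn \cite{Kuh}.
\item[(U2)] If $A$ is $E(n)$-local, the fiber of $sl_1A\to L_n\,sl_1A$ has no homotopy in degrees greater than $n$ (\cite[Theorem 4.11]{AHR}; see also \cite{BCSY}).
\item[(U3)] The map $\ell:sl_1KU_W\to L_{K(1)}sl_1KU_W\simeq KU_W$ acts on $\pi_{2k}=W\beta^k$ by $1-p^{k-1}\sigma$. This is Rezk's formula \cite[Theorem 1.9]{Rez}, since the Frobenius power operation acts on $\pi_{2k}KU_W$ by $p^k\sigma$.
\end{enumerate}

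Put $D_h(U)=\Sigma^{h-1}C_hR_U$.

\begin{lem}\label{weights}
Let $U$ be affine, with $B=\pi_0R_U$, and let $1\leq h\leq n$. Then $\Psi$ acts on $\pi_tF(Y,D_h(U))$ as multiplication by $r^{\lceil t/2\rceil}$. Moreover,
\[
\pi_0F(Y,D_h(U))=\Hom_B\bigl((R_U)_0Y,\ \pi_0D_h(U)\bigr).
\]
\end{lem}
\begin{proof}
Write $E=R_U$. Call an automorphism of an evenly graded group \emph{standard} if it is multiplication by $r^j$ in degree $2j$. Thus $\psi$ is standard on $E_*$.

By Landweber exactness and the localization and smash product theorems \cite[Section 7.5]{Rav},
\begin{equation}\label{chromatic}
\pi_*D_h(U)=v_h^{-1}E_*/(p^\infty,v_1^\infty,\ldots,v_{h-1}^\infty).
\end{equation}
This module is obtained from $E_*$ by alternately inverting an element and passing to a quotient. Each step is induced by a $\psi$-equivariant map of $E$-modules. So $\psi$ is standard on \eqref{chromatic}.

The ring $MU_*\tmf$ is even, and its associated stack is the moduli stack $\mathcal M_{\mathrm{cub}}$ of cubic curves \cite[Section 5]{Mat}. Hence $E_*\tmf$ is even, and
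\[
\mathrm{Spec}\,E_0\tmf=\mathrm{Spec}\,B\times_{\mathcal M_{\mathrm{fg}}}\mathcal M_{\mathrm{cub}},
\]
where $\mathcal M_{\mathrm{fg}}$ is the stack of formal groups. The map $\mathcal M_{\mathrm{cub}}\to\mathcal M_{\mathrm{fg}}$ is flat at smooth and nodal cubics, and everywhere in characteristic zero. The cuspidal cubic in characteristic $p$ has infinite height, so it does not occur in the fiber product. Thus $E_0Y$ is a flat $B$-module. It is countably generated and $B$ is noetherian, so its projective dimension is at most one. It is also torsion free, so a rational computation shows that $\psi\wedge\psi_Y$ is standard on $E_*Y$.

The universal coefficient spectral sequence for the $E$-modules $E\wedge Y$ and $D_h(U)$ now gives
\begin{align*}
\pi_{2j}F(Y,D_h(U))&=\Hom_B(E_0Y,\pi_{2j}D_h(U)),\\
\pi_{2j-1}F(Y,D_h(U))&=\Ext^1_B(E_0Y,\pi_{2j}D_h(U)).
\end{align*}
Our automorphisms are the identity on $B$ and on $E_0Y$, and they are $r^j$ on $\pi_{2j}D_h(U)$. By naturality, $\Psi$ acts by $r^j$ on both groups.
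\end{proof}

Put
\begin{equation}\label{poly}
P(T)=\prod_{t=1}^{n-1}\bigl(T-r^{\lceil t/2\rceil}\bigr)^{t+1}.
\end{equation}

\begin{thm}[Integrality]\label{integrality}
Let $\alpha\in[Y,sl_1R\QZ]$. Suppose that for every split CM point $x$, the composite
\[
Y\xrightarrow{\ \alpha\ }sl_1R\QZ\xrightarrow{\ \ev_x\ }sl_1KU_W\QZ\xrightarrow{\ \ell\ }KU_W\QZ
\]
is null. Then $P(\Psi)\alpha=0$.
\end{thm}
\begin{proof}
\emph{Step 1: the chromatic filtration.}
Let $Z_h$ be the cofiber of $L_h\,sl_1R\to L_0\,sl_1R$. By (U2), the fiber of $sl_1R\QZ\to Z_n$ has no homotopy above degree $n+1$. By \eqref{conn}, $Y$ has no homotopy below degree $n+2$. Hence $[Y,sl_1R\QZ]$ injects into $[Y,Z_n]$.

We have $Z_0=0$, and (U1) gives $\psi$-equivariant fiber sequences
\[
C_hR\to Z_h\to Z_{h-1}.
\]
Thus $[Y,Z_n]$ has a $\Psi$-stable filtration whose successive quotients are subquotients of
\[
[Y,C_hR]=\pi_{h-1}F(Y,D_h(S)),\qquad 1\leq h\leq n.
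\]

\emph{Step 2: the height strata.}
Let $S_h\subset S$ be the closed subset where the formal group has height at least $h$. It is cut out by the regular sequence $v_1,\ldots,v_{h-1}$, so its dimension is at most $n-h$. Every finite subset of $S$ lies in an affine open set. Applying this to generic points and inducting on dimension, we cover $S_h$ by affine open subsets $U_0,\ldots,U_{n-h}$ of $S$.

The presheaf $D_h$ satisfies descent for finite open covers, because $C_h$ is exact. By \eqref{chromatic}, it vanishes on open sets disjoint from $S_h$. The Mayer--Vietoris sequence therefore gives $D_h(S)\simeq D_h(U_0\cup\cdots\cup U_{n-h})$.

The \v Cech spectral sequence of this cover filters $\pi_{h-1}F(Y,D_h(S))$, compatibly with $\Psi$. The successive quotients are subquotients of
\begin{equation}\label{cech}
\prod_{i_0<\cdots<i_s}\pi_{h-1+s}F\bigl(Y,D_h(U_{i_0}\cap\cdots\cap U_{i_s})\bigr),\qquad 0\leq s\leq n-h.
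\end{equation}
The intersections are affine. By Lemma \ref{weights}, $\Psi$ acts on \eqref{cech} by $r^{\lceil t/2\rceil}$, where $t=h-1+s$. We have $0\leq t\leq n-1$, and each value of $t$ comes from $t+1$ pairs $(h,s)$. The value $t=0$ comes only from $(h,s)=(1,0)$, which gives the top quotient of the whole filtration. It remains to show that $\alpha$ vanishes in this quotient.

\emph{Step 3: the top quotient.}
Let $U$ be affine. By Lemma \ref{weights}, the image of $\alpha$ in $[Y,C_1R_U]$ is determined by a homomorphism
\[
(R_U)_0Y\to\pi_0C_1R_U .
\]
By \eqref{chromatic}, the target is a $p$-power torsion group. Its $p$-torsion subgroup is the ring of functions on the ordinary locus of $U$.

The map $\ev_x$ sends $\pi_0C_1R_U$ to $\pi_0C_1KU_W=W\otimes\IQ/\ZZ$. On $p$-torsion it is evaluation at the reduction of $x$. By the hypothesis and the naturality in (U1), it kills every value of our homomorphism, for every split CM point $x$ reducing into $U$. A nonzero value would have a nonzero $p$-torsion multiple. This would be a nonzero function on the reduced ordinary locus of $U$ that vanishes at all these reductions, contrary to Lemma \ref{dense}. So the homomorphism is zero.
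\end{proof}

\section{An $E_\infty$ orientation}\label{orientation}

Let $N_0$ be the largest power of $p$ dividing $2P(1)$, with $P$ as in \eqref{poly}. If $n<2p-2$, then $p$ is odd, and every exponent $\lceil t/2\rceil$ in \eqref{poly} is less than $p-1$. Since $r$ is a primitive root,
\begin{equation}\label{Nzero}
N_0=1\qquad\text{whenever } n<2p-2 .
\end{equation}
Put $N=\epsilon N_0$, with $\epsilon$ as in Section \ref{theta}. We refer to the ring homomorphism $\pi_{2*}\TAF\otimes\IQ\to H^0(\widehat\Sh,\omega^*)\otimes\IQ$ as the \emph{edge map}.

\begin{thm}[A Witten genus for $\TAF$]\label{main}
Let $n\geq3$, let $p$ be any prime split in $K$, and let the level be neat. For every auxiliary lattice $M$, there is a map of $E_\infty$ ring spectra
\[
\MT_N\longrightarrow\TAF
\]
whose characteristic map, followed by the edge map, sends $f\in\MF_{k-4m}$ to $N\Phi_f$ for all $k$. If $n<2p-2$ and $M$ is invariant, then $N=1$.
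\end{thm}
\begin{proof}
Consider the \v Cech spectral sequence for $\pi_*R$ attached to a finite affine cover of $S$. Its $E_2$-terms are the groups $H^s(\widehat\Sh,\omega^j)$, on which $\psi$ acts by $r^j$. The differentials change $j$, so they vanish rationally. It follows that the edge map identifies the $r^k$-eigenspace of $\psi$ on $\pi_{2k}R\otimes\IQ$ with $H^0(\widehat\Sh,\omega^k)\otimes\IQ$. By Proposition \ref{kummer}, we may define
\[
b:Y\to(sl_1R)_\IQ
\]
by letting $b(f)$ be the eigenvector lifting $\Phi_f$. Then $\Psi b=b$. Put
\[
\alpha=\epsilon(\bar b-\mu_R)\in[Y,sl_1R\QZ].
\]

We check the hypothesis of Theorem \ref{integrality}. Let $x$ be a split CM point. By naturality and Lemma \ref{criterion}, $\ev_x\mu_R=\mu_{KU_W}$ is the image of $b^{\hat A}$. By \eqref{abs}, Lemma \ref{evaluation}, and (U3), the class $\ell\,\ev_x\alpha$ is the image of the map $Y\to(KU_W)_\IQ$ given by
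\[
f\longmapsto\epsilon\bigl(1-p^{k-1}\sigma\bigr)\Bigl(\Phi_f(x)+\frac{B_k}{2k}c_f(0)\Bigr)\beta^k .
\]
The $KU$-module $KU_W\QZ$ has divisible homotopy groups, so
\[
[Y,KU_W\QZ]=\Hom(KU_0Y,\ W\otimes\IQ/\ZZ).
\]
Let $y\in KU_0Y$, and write its rational image as $\sum_k\beta^{-k}f_k$. The homomorphism attached to $\ell\,\ev_x\alpha$ sends $y$ to the class modulo $W$ of the expression in \eqref{kummereq}.

The composite $KU\wedge Y\to KU\wedge KU[[q]]\to KU[[q]]$ sends $y$ to $\sum_kf_k(q)$, which is therefore $p$-integral. For $d$ prime to $p$, we may first apply to the factor $KU$ the Adams operation that multiplies $\beta$ by $d^{-1}$. This shows that $\sum_kd^kf_k(q)$ is $p$-integral. So $(f_k)$ is a divided congruence, and Proposition \ref{kummer} gives $\ell\,\ev_x\alpha=0$.

Theorem \ref{integrality} now gives $P(\Psi)\alpha=0$. By Lemma \ref{adams}, $\Psi$ fixes $2\alpha$, so $2P(1)\alpha=0$. Since we work $p$-locally, $N_0\alpha=0$. In other words, $N\bar b=N\mu_R$. By Lemma \ref{criterion}, $Nb$ is the characteristic map of an $E_\infty$ map $\MT_N\to R$. The last assertion follows from \eqref{Nzero}.
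\end{proof}

\begin{rmk}
Fix $V$ and a neat level in $GU(V)(\mathbb A^\infty)$, and let $p$ vary. A single lattice $M$ is then auxiliary for all but finitely many split $p$, and the numbers $|\Gamma_iM|$ do not depend on $p$. Hence $N=1$ for all but finitely many split $p$.
\end{rmk}

\begin{rmk}
The proof uses the forms $\Phi_f$ only through Proposition \ref{kummer}. So when $n<2p-2$, any family of linear maps $\MF_{k-4m}\to H^0(\Sh,\omega^k)\otimes\IQ$ that satisfies \eqref{kummereq} with $\epsilon=1$ comes from an $E_\infty$ map $\MT_1\to\TAF$. No further condition at heights greater than one has to be imposed.
\end{rmk}

We now compute the genus. Let $X$ be a closed manifold of dimension $2k$, let $\xi\in Y^0(X)$ have $q$-expansion $\sum_j\xi_jq^j$, and suppose given an identification of $N\xi_0$ with $TX-\dim X$. Then $-\xi$ lifts the stable normal bundle, and so defines a class $[X,\xi]\in\pi_{2k}\MT_N$.

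\begin{cor}[The genus]\label{genus}
Suppose that $M$ is invariant. The series
\[
\int_X\hat A(X)\,\ch\bigotimes_{\lambda\in P_e}\Sym_{q^\lambda}\bigl(N\xi_{Q(\lambda)}\otimes\IC\bigr)
\]
is the expansion of a modular form of weight $k$ on $\CC(M)$ with integral coefficients. Its restriction to $\CC(V)$, multiplied by $(2\pi i/\Omega)^k$, is the image of $[X,\xi]$ under the orientation of Theorem \ref{main} followed by the edge map.
\end{cor}
\begin{proof}
The rational image of $\xi$ has components
\[
\gamma_l=\sum_j\ch_l(\xi_j\otimes\IC)\,q^j\in H^{2l}(X;\MF_{l-4m}).
\]
By the definition of the characteristic map, the image of $[X,\xi]$ is
\[
\int_X\exp\Bigl(N\sum_l\Phi_{\gamma_l}\Bigr)=\Bigl(\frac{2\pi i}{\Omega}\Bigr)^k\int_X\exp\Bigl(N\sum_lG_{\gamma_l}\Bigr)\Big|_{\CC(V)} .
\]
The last integral is a polynomial in Gritsenko lifts that is homogeneous of weight $k$, so it is a modular form on $\CC(M)$.

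Now substitute \eqref{expansion}. The constant terms add up to $\log\hat A(N\xi_0)=\log\hat A(X)$. For a virtual complex bundle $\eta$ of rank zero,
\[
\log\ch\,\Sym_t(\eta)=\sum_{d\geq1}\sum_ld^{\,l-1}t^d\,\ch_l(\eta).
\]
So the terms indexed by $\lambda$ add up to $\log\ch\,\Sym_{q^\lambda}(N\xi_{Q(\lambda)}\otimes\IC)$. This proves the formula. Its coefficients are indices of twisted Dirac operators on the spin manifold $X$, and hence are integers.
\end{proof}

Finally, let $Y_0$ be the fiber of $\kappa:Y\to\Sigma^{8m}ko$. Then $\pi_{2k}Y_0\otimes\IQ$ is the space of cusp forms in $\MF_{k-4m}$.

\begin{cor}[A topological theta lift]\label{cusp}
There is a map of spectra $Y_0\to gl_1\TAF$ whose effect on rational homotopy, followed by the edge map, is $f\mapsto N\Phi_f$.
\end{cor}
\begin{proof}
The map $\mu_R$ factors through $\kappa$. So $N\bar b=N\mu_R$ vanishes on $Y_0$, and the restriction of $Nb$ to $Y_0$ lifts to $sl_1R$.
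\end{proof}

\end{document}
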